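\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\trunc}{trunc}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\T}{\mathfrak T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
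\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\et}{\textit{\'et}}
\newcommand{\set}{\textit{s\'et}}
\newcommand{\Nis}{\mathrm{Nis}}

\title{Purity and duality for tame cohomology in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove cohomological purity for the logarithmic de Rham-Witt sheaves on the tame site of $\Spa(X,S)$ for every regular noetherian scheme~$X$ of characteristic~$p$, without assuming resolution of singularities.
We also prove purity for the $p$-adic tame Tate twists on smooth schemes over Dedekind domains with perfect residue fields.
Finally, we show that Poincar\'e duality holds in every dimension and for all sheaves of $\Z/p^m\Z$-modules.
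\end{abstract}

\maketitle

\section{Introduction}

A morphism of schemes $X \to S$ gives rise to a discretely ringed adic space $\Spa(X,S)$, whose tame site was defined by H\"ubner in \cite{HueAd}.
This site does not allow wildly ramified coverings.
The purpose of the restriction is to recover, for $p$-torsion coefficients in residue characteristic~$p$, the theorems that \'etale cohomology satisfies for invertible coefficients.
For smooth curves over a perfect field, H\"ubner established two of these in \cite{HueCurves}: cohomological purity and Poincar\'e duality.
In this article we prove both in arbitrary dimension.

We begin with purity.
On a regular $\F_p$-scheme~$X$ let $\nu_m(n) = W_m\Omega^n_{X,\log}$ be the logarithmic de Rham-Witt sheaf, with $\nu_m(n)=0$ for $n<0$.
Let $i:Z \to X$ be a regular closed subscheme of codimension~$c$.
In the \'etale topology $Ri^!\nu_m(n)$ has the expected cohomology $\nu_m(n-c)$ in degree~$c$, but in general it also has cohomology in degree $c+1$ (see \cite{Milne86}, \S 2).
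The expectation formulated in \cite{HueCurves} is that only degree~$c$ survives in the tame topology.
Beyond curves, the known proofs rest on resolution of singularities.
Under this hypothesis the case $n=0$ is treated in \cite{HueAd}, Corollary~14.5 and \cite{HS}, Theorem~15.2, and the general case by Koubaa in \cite{Kou}.
Without it, L\"uders proves the statement in degrees $\le c$ and records the full statement as a conjecture (\cite{Lue}, Proposition~4.4 and Conjecture~2.9).
Some of these papers use the algebraic tame site, which is compared with the adic one in \cite{HS}, \S 14.
Our first result removes the hypothesis.

\begin{theorem} \label{intro-purity}
Let~$X$ be a regular noetherian $\F_p$-scheme, $Z \subseteq X$ a regular closed subscheme of pure codimension~$c$, and $X \to S$ any morphism of schemes.
Consider $i: \cZ = \Spa(Z,S) \to \cX = \Spa(X,S)$.
Then for all $m \ge 1$ and $n \in \Z$ there is a canonical isomorphism
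\[
 \nu_m(n-c)[-c] \overset{\sim}{\longrightarrow} Ri^!\nu_m(n)
\]
in the tame and in the strongly \'etale topology.
In particular,
\[
 H^{q-c}(\cZ_t,\nu_m(n-c)) \cong H^q_{\cZ}(\cX_t,\nu_m(n)) \quad \text{for all } q.
\]
\end{theorem}

The method also applies in mixed characteristic.
There the coefficients are the $p$-adic tame Tate twists $\T_m(n)$ of \cite{Lue}, whose adic version we define in Section~\ref{proof-purity}.
On an $\F_p$-scheme $\T_m(n) = \nu_m(n)[-n]$.
For~$Z$ in the special fibre, L\"uders proves purity in degrees $\le n+c$, on semistable schemes.
For smooth schemes we obtain it in all degrees, and for horizontal~$Z$ as well.

\begin{theorem} \label{intro-mixed}
Let~$B$ be the spectrum of a field or of a Dedekind domain, with perfect residue fields at all points.
Let~$X$ be smooth of finite type over~$B$ and let $Z \subseteq X$ be a closed subscheme of pure codimension~$c$ that is smooth over~$B$ or over a closed point of~$B$.
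Then for every morphism $X \to S$ and all $m \ge 1$ and $n \in \Z$ there is a canonical isomorphism
\[
 \T_m(n-c)[-2c] \overset{\sim}{\longrightarrow} Ri^!\T_m(n)
\]
on the tame site of $\Spa(Z,S)$.
\end{theorem}

Both theorems are proved in Section~\ref{purity-sec} by showing that tame local cohomology agrees with Nisnevich local cohomology.
We realize a henselian local ring at a closed point of a projective line over a local ring of smaller dimension.
By induction the failure of purity is concentrated at the closed points, so it can be read off from the global cohomology of the projective line.
That cohomology is determined by a bound on the cohomological dimension, which we establish in Section~\ref{cohdim-sec}.
Concentrating an obstruction at closed points and then killing it globally is a device of Deligne \cite{Del}.
Using the projective line in place of homotopy invariance goes back to Gabber (see \cite{CTHK}) and plays a similar role for the cdh topology in \cite{EM}.

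Our second topic is Poincar\'e duality.
In \cite{HueCurves} it is proved for \emph{horizontally} constructible sheaves of $\F_p$-modules on smooth curves, and it is not expected there to extend to all constructible sheaves.
It turns out that no condition on the sheaf is needed.

\begin{theorem} \label{intro-duality}
Let~$X$ be a smooth separated scheme of finite type and pure dimension~$d$ over a perfect field~$k$ of characteristic~$p$, and let $\pi: \cX = \Spa(X,k) \to \Spa(k,k)$.
For every sheaf~$\cF$ of $\Z/p^m\Z$-modules on the tame or the strongly \'etale site of~$\cX$ the trace map induces a quasi-isomorphism
\[
 R\Hom_{\cX}(\cF,\nu_m(d))[d] \longrightarrow R\Hom_k(R\pi_!\cF,\Z/p^m\Z).
\]
\end{theorem}

The proof, given in Section~\ref{duality-sec}, also covers singular~$X$.
It does not use purity.
It is a short reduction to the \'etale duality theorem of Moser and Geisser.

\section{Preliminaries} \label{prelim-sec}

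We fix a prime~$p$ and an integer $m \ge 1$ and write $\Lambda = \Z/p^m\Z$ and $\nu(n) = \nu_m(n)$.
Unless stated otherwise, sheaves are sheaves of $\Lambda$-modules and complexes are bounded below.
The letter~$\tau$ stands for the tame topology~$t$ or the strongly \'etale topology~$\set$.
Canonical truncation is denoted by $\trunc_{\le n}$.

A point of $\cX = \Spa(X,S)$ consists of a point $x \in X$ (its support), a valuation ring~$V$ of~$k(x)$, and a compatible morphism $\Spec V \to S$.
We call it a \emph{$p$-point} if~$V$ has residue characteristic~$p$.
If~$X$ is an $\F_p$-scheme, all points are $p$-points.
If $X \to S$ factors through a proper morphism $T \to S$, then $\Spa(X,T) = \Spa(X,S)$.

\subsection{Localizations}

A \emph{strongly henselian pair} $(A,A^+)$ consists of a henselian local ring~$A$, with residue field~$K$, and the preimage $A^+ \subseteq A$ of a strictly henselian valuation ring~$K^+$ of~$K$.
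The ring~$A^+$ is then strictly henselian, and $\Spa(A,A^+)$ has a unique closed point, given by $(K,K^+)$.
The residue characteristic~$\ell$ of the pair is that of~$K^+$.
The pair is \emph{tamely henselian} if in addition the absolute Galois group of~$K$ is a pro-$\ell$-group (trivial if $\ell = 0$).
We say \emph{$\tau$-henselian} to treat both notions at once.

We use the following facts from \cite{HueAd}, \S\S 5 and~6.
The stalks at geometric points form a conservative family on~$\cX_\tau$.
The localization of~$\cX$ at a geometric point is $\Spa(A,A^+)$ for a $\tau$-henselian pair with~$A$ ind-\'etale over~$X$.
On the spectrum of a $\tau$-henselian pair, taking global sections is the same as taking the stalk at the closed point.
Finally, $\tau$-cohomology commutes with cofiltered limits of quasi-compact quasi-separated spaces along affinoid transition maps, also for direct systems of sheaves.

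\begin{lemma} \label{exact}
Let $(A,A^+)$ be strongly henselian of residue characteristic~$p$.
Then the functor $\Gamma(\Spa(A,A^+)_\tau,-)$ is exact, and it is a subfunctor of the stalk at the closed point.
\end{lemma}

\begin{proof}
For $\tau = \set$ it is the stalk functor.
The tame henselization of $(A,A^+)$ is a limit of Galois coverings, with group~$\Delta$ of order prime to~$p$.
So for $\tau = t$ the global sections of~$\cF$ are the $\Delta$-invariants of its stalk.
\end{proof}

\subsection{Comparison with the \'etale and the Nisnevich site}

Let~$X$ be noetherian.
For~$\cU$ in~$\cX_\tau$ the trivial valuations in~$\cU$ form an \'etale $X$-scheme~$\cU^\circ$.
For instance, $\Spa(E,E^+)^\circ = \Spec E$.
The functor $\cU \mapsto \cU^\circ$ preserves finite limits and coverings, so it defines a morphism of topoi $\sigma : X_{\et} \to \cX_\tau$.

For a Nisnevich sheaf~$G$ on~$X$ let $\rho^*G$ be the sheaf associated with $\cU \mapsto G(\cU^\circ)$.
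Its stalk at a geometric point with localization $\Spa(A,A^+)$ is~$G(A)$.
As~$A$ is henselian and ind-\'etale over~$X$, the functor $G \mapsto G(A)$ is a point of the Nisnevich topos.
Hence~$\rho^*$ is exact and commutes with colimits, and we have morphisms of topoi
\[
 X_{\et} \overset{\sigma}{\longrightarrow} \cX_\tau \overset{\rho}{\longrightarrow} X_{\Nis}
\]
whose composite is the usual change of topology~$\varepsilon$.
If~$X$ is an $\F_p$-scheme, the sheaf $\nu(n)$ on~$\cX_\tau$ is $\sigma_*\nu(n) = \rho^*\nu(n)$.
For a complex~$G$ on~$X_{\Nis}$ we write
\[
 \kappa_{X,S} : R\Gamma(X_{\Nis},G) \longrightarrow R\Gamma(\Spa(X,S)_\tau,\rho^*G)
\]
for the pullback map.

Let $f : Y \to X$ be of finite type and $\cY = \Spa(Y,S)$.
Since $(\cU \times_{\cX} \cY)^\circ = \cU^\circ \times_X Y$, there is a natural map
\[
 \beta_f : \rho^*Rf_*G \longrightarrow Rf_*\rho^*G
\]
for every complex~$G$ on~$Y_{\Nis}$.
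By passing to the limit, its stalk at a geometric point with localization $\Spa(A,A^+)$ is $\kappa_{Y_A,A^+}$.
Moreover, $\kappa_{Y,S}$ is the map $\kappa_{X,S}$ for $Rf_*G$, followed by $R\Gamma(\beta_f)$.

Now let $i : Z \to X$ be a closed immersion with open complement $j : U \to X$.
Then $\rho^*i_* = i_*\rho^*$, as one sees on stalks.
By adjunction we obtain
\[
 \gamma_i(G) : \rho^*Ri^!G \longrightarrow Ri^!\rho^*G
\]
for every complex~$G$ on~$X_{\Nis}$.
For a further closed immersion $a : Z' \to Z$ we have
\begin{equation} \label{transitive}
 \gamma_{ia}(G) = Ra^!(\gamma_i(G)) \circ \gamma_a(Ri^!G).
\end{equation}
The maps~$\gamma_i$ and~$\beta_j$, together with the identity of~$\rho^*G$, form a morphism of localization triangles.
Hence, at a geometric point of $\Spa(Z,S)$ whose localization in~$\cX$ is $\Spa(A,A^+)$,
\begin{equation} \label{criterion}
 \gamma_i(G) \text{ is an isomorphism} \iff \kappa_{U_A,A^+} \text{ is an isomorphism for } G.
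\end{equation}
All of these constructions commute with passage to a localization of~$\cX$.

\section{Cohomological dimension} \label{cohdim-sec}

The following proposition rests on the description of $\tau$-cohomology as a colimit of \'etale cohomology groups of models.
This description is due to H\"ubner (\cite{HueBC}, Corollary~5.7; see also \cite{MRS}, Theorem~1).
As we need it for the tame topology in mixed characteristic, we include the argument.

\begin{proposition} \label{cd}
Let~$R$ be a strictly henselian local ring of residue characteristic~$p$, let~$Y$ be a quasi-compact separated $R$-scheme, and let~$\cF$ be a sheaf on $\cY_\tau$, where $\cY = \Spa(Y,R)$.
\begin{enumerate}
 \item[(i)] If the stalks of~$\cF$ vanish at all $p$-points, then $H^q(\cY,\cF) = 0$ for all~$q$.
 The same holds for complexes.
 \item[(ii)] Suppose that $R = A^+$ for a strongly henselian pair $(A,A^+)$ and that~$Y$ is proper over~$A$ with closed fibre of dimension $\le d$.
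 Then $H^q(\cY,\cF) = 0$ for $q > d$.
\end{enumerate}
\end{proposition}

\begin{proof}
By a model we mean a factorization $Y \to T \to \Spec R$ into an affine, schematically dominant morphism and a proper one.
Models exist by \cite{Tem}, Theorem~1.1.3.
They form a cofiltered system, whose limit is Temkin's relative Riemann-Zariski space.
We have $\cY = \Spa(Y,T)$, and sending an \'etale $T$-scheme~$W$ to $\Spa(Y \times_T W,W)$ defines a morphism $c_T : \cY_\tau \to T_{\et}$.
Let~$G_T^b$ be the restriction of $R^bc_{T*}\cF$ to the closed fibre~$T_s$.
The Leray spectral sequences and the proper base change theorem (\cite{SGA4}, Expos\'e~XII, Corollaire~5.5) yield
\begin{equation} \label{leray}
 E_2^{ab} = \colim_T H^a(T_s,G_T^b) \Longrightarrow H^{a+b}(\cY,\cF).
\end{equation}
We claim that $E_2^{ab} = 0$ for $b > 0$, and also for $b = 0$ in the situation of~(i).
Fix such a~$b$.

First consider a compatible family~$\bar t$ of geometric points of the schemes~$T_s$, with underlying points~$t$.
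Set
\[
 E_0^+ = \colim_T \cO_{T,t}, \qquad E_0 = \colim_T \cO(Y \times_T \Spec \cO_{T,t}).
\]
By \cite{Tem}, Proposition~2.2.1, the ring~$E_0$ is local, with maximal ideal~$\n$, say, and~$E_0^+$ is the preimage of a valuation ring~$V$ of $E_0/\n$.
Let~$E^+$ be the strict henselization of~$E_0^+$ at~$\bar t$ and $E = E_0 \otimes_{E_0^+} E^+$.
Then
\[
 \colim_T\, (G^b_T)_{\bar t} = H^b(\Spa(E,E^+),\cF).
\]
By flatness $E^+ \subseteq E$ and $\n E^+ = \n E$.
The quotients by this ideal are the strict henselization of~$V$ and its field of fractions.
As $(E^+,\n E)$ is a henselian pair, so is $(E,\n E)$.
Thus $(E,E^+)$ is strongly henselian of residue characteristic~$p$, and the colimit of the stalks vanishes by Lemma~\ref{exact}.

Next take a section of~$G_T^b$ over a quasi-compact \'etale $T_s$-scheme~$W$.
For every model~$T'$ over~$T$ it induces a section of~$G^b_{T'}$ over $W \times_T T'$.
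The supports of these sections form an inverse system of spaces that are compact in the constructible topology.
By the previous paragraph their limit is empty, so one of them is empty.
Every class in $H^a(T_s,G_T^b)$ comes from a subsheaf generated by finitely many such sections.
It therefore vanishes on some~$T'$, which proves the claim.
Assertion~(i) follows, for complexes by the hypercohomology spectral sequence.

In the situation of~(ii) let~$\m$ be the maximal ideal of~$A$, so that $A = R_\m$ and $R/\m = K^+$.
The morphism $Y \to T_A$ is proper, affine and dominant, hence finite and surjective.
So $\dim T_K \le d$.
An element $r \in R \setminus \m$ is invertible on~$Y$, hence not a zero divisor on~$T$, and it satisfies $r\m = \m$.
It follows that $\cO_T/\m\cO_T$ is torsion free over~$K^+$.
Thus $T \otimes_R K^+$ is flat and of finite type over a valuation ring, and $\dim T_s \le \dim T_K \le d$ (\cite{EGA}, 14.3.10).
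A scheme of finite type and dimension $\le d$ over a separably closed field of characteristic~$p$ has cohomological $p$-dimension $\le d$ (\cite{SGA4}, Expos\'e~X, Corollaire~5.2).
Now~(ii) follows from~(\ref{leray}).
\end{proof}

\begin{remark}
If~$R$ is a separably closed field of characteristic~$p$ and~$Y$ is separated of finite type, all models have dimension at most $\dim Y$.
The proof then gives $H^q(\cY,\cF) = 0$ for $q > \dim Y$ and every~$\cF$.
For curves, \cite{HueCurves} obtains the bound~$1$ for horizontally constructible sheaves and the bound~$3$ in general.
\end{remark}

\section{Cohomological purity} \label{purity-sec}

\subsection{Motivic complexes}

\begin{definition}
A noetherian scheme is \emph{admissible} if it is a cofiltered limit, along affine \'etale transition maps, of smooth $B$-schemes of finite type, for some~$B$ as in Theorem~\ref{intro-mixed}.
An \emph{admissible pair} is a $\tau$-henselian pair $(A,A^+)$ of residue characteristic~$p$ such that $\Spec A$ is admissible.
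\end{definition}

If~$X$ is admissible, so are~$\P^1_X$, the open subschemes of~$X$, and the henselian local schemes that are ind-\'etale over~$X$.
The residue fields of~$X$ are admissible too, because those of~$B$ are perfect.

On an admissible scheme~$X$ let $\Lambda(n)$ be Bloch's cycle complex modulo~$p^m$, viewed on~$X_{\Nis}$, with $\Lambda(n) = 0$ for $n<0$.
Put $\Lambda(n)_{\et} = \varepsilon^*\Lambda(n)$ and let $\pi : \P^1_X \to X$ be the projection.
We need four known facts, for $n \ge 0$.

\begin{enumerate}
 \item[(M1)] We have $\Lambda(n) \cong \trunc_{\le n}R\varepsilon_*\Lambda(n)_{\et}$, and this complex lies in degrees $[0,n]$.
 If~$p$ is invertible on~$X$, then $\Lambda(n)_{\et} = \mu_{p^m}^{\otimes n}$.
 If~$X$ is an $\F_p$-scheme, then $\Lambda(n) = \nu(n)[-n]$.
 \item[(M2)] For a closed immersion $i : Z \to X$ of admissible schemes of pure codimension~$c$ we have $Ri^!\Lambda(n) \cong \Lambda(n-c)[-2c]$.
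 \item[(M3)] Nisnevich cohomology with coefficients in $\Lambda(n)$ is $\A^1$-invariant.
 With~(M2) this gives a distinguished triangle $\Lambda(n-1)[-2] \to R\pi_*\Lambda(n) \to \Lambda(n)$.
 \item[(M4)] The complex $\Lambda(n)_{\et}$ is isomorphic to the syntomic complex, which is functorial for all morphisms of schemes and satisfies the projective bundle formula.
 In particular, every class in $H^{n+1}(\P^1_{X,\et},\Lambda(n)_{\et})$ has the form $\pi^*a + c_1(\cO(1)) \cup \pi^*b$, where the second term is absent for $n=0$.
\end{enumerate}

For (M1) see \cite{GL} and \cite{Gei04}, Theorem~1.2 and Corollary~4.4; the Bloch-Kato conjecture assumed there is now a theorem of Rost and Voevodsky.
Facts (M2) and (M3) are the localization and homotopy theorems of Bloch and Levine (see \cite{Lev} and \cite{Gei04}, \S 3).
For (M4) see \cite{Gei04}, Theorem~1.3, \cite{BM}, Theorem~5.8, and \cite{BL}, Theorem~9.1.1.
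For Theorem~\ref{intro-purity} only $\F_p$-schemes are needed, and there (M4) is the projective bundle formula for $\nu(n)$ proved in \cite{Gros}.

Comparing stalks and using (M1), we see that adjunction induces an isomorphism
\begin{equation} \label{truncation}
 \rho^*\Lambda(n) \overset{\sim}{\longrightarrow} \trunc_{\le n}R\sigma_*\Lambda(n)_{\et}.
\end{equation}

\begin{definition}
Let~$R$ be a ring and~$Y$ an admissible scheme over~$R$.
We say that $(Y,R)$ is \emph{good} if $\kappa_{Y,R}$ is an isomorphism for all the complexes~$\Lambda(n)$.
An admissible pair $(A,A^+)$ is \emph{pure} if $(U,A^+)$ is good, where~$U$ is the punctured spectrum of~$A$.
\end{definition}

\subsection{The projective line}

\begin{lemma} \label{local-good}
Let $(A,A^+)$ be strongly henselian of residue characteristic~$p$ with $\Spec A$ admissible.
Then $(\Spec A,A^+)$ is good.
\end{lemma}

\begin{proof}
By Lemma~\ref{exact}, taking global sections on $\Spa(A,A^+)_\tau$ commutes with truncation.
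By (M1) and~(\ref{truncation}), the source and the target of~$\kappa$ thus both map isomorphically to $\trunc_{\le n}R\Gamma(A_{\et},\Lambda(n)_{\et})$.
\end{proof}

\begin{lemma} \label{line-local}
For every admissible pair $(A,A^+)$ the pair $(\P^1_A,A^+)$ is good.
\end{lemma}

\begin{proof}
Write $P = \P^1_A$ and $\cP = \Spa(P,A^+)$ and consider
\[
 H^q(P_{\Nis},\Lambda(n)) \overset{\kappa}{\longrightarrow} H^q(\cP_\tau,\rho^*\Lambda(n)) \longrightarrow H^q(P_{\et},\Lambda(n)_{\et}).
\]
For $q \le n$ the second map and the composite are bijective by~(\ref{truncation}) and (M1).
For $q \ge n+2$ the first group vanishes by (M1) and (M3), and the second by Proposition~\ref{cd}~(ii) with $d=1$.

For $q = n+1$ the first group is the subgroup of those \'etale classes that vanish locally for the Nisnevich topology.
The second is the subgroup of those that vanish locally on~$\cP_\tau$.
Take a class in the second group and write it as $\pi^*a + c_1(\cO(1)) \cup \pi^*b$ by (M4).
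The second summand vanishes Zariski locally, so it suffices to show that $a = 0$.

Consider the point of~$\cP$ given by the $K$-rational point~$\infty$ of the closed fibre and the valuation ring~$K^+$.
As $(K,K^+)$ is $\tau$-henselian, the ring of its localization is the henselization $\cO^h_{P,\infty}$.
Hence $\pi^*a$ vanishes on $\cO^h_{P,\infty}$.
The section at infinity is a retraction of $A \to \cO^h_{P,\infty}$, and therefore $a = 0$.
\end{proof}

\begin{corollary} \label{line-global}
Let~$R$ be a strictly henselian local ring of residue characteristic~$p$ and~$U$ a separated admissible $R$-scheme.
If $(U,R)$ is good, so is $(\P^1_U,R)$.
\end{corollary}

\begin{proof}
Set $\cU = \Spa(U,R)$.
The map $\kappa_{\P^1_U,R}$ is the composite
\[
 R\Gamma(U_{\Nis},R\pi_*\Lambda(n)) \longrightarrow R\Gamma(\cU,\rho^*R\pi_*\Lambda(n)) \overset{\beta_\pi}{\longrightarrow} R\Gamma(\cU,R\pi_*\rho^*\Lambda(n)).
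\]
The first map is an isomorphism by the hypothesis and the triangle in (M3).
By Lemma~\ref{line-local}, $\beta_\pi$ is an isomorphism at all $p$-points.
So the second map is an isomorphism by Proposition~\ref{cd}~(i).
\end{proof}

\subsection{Purity at a point}

For a closed immersion $i : Z \to X$ of admissible $S$-schemes let $\cC_i(n)$ denote the cone of $\gamma_i(\Lambda(n))$.
It is a complex on $\Spa(Z,S)_\tau$.

\begin{lemma} \label{two-of-three}
Let $S = \Spec R$ and suppose that $(X,R)$ and $(Z,R)$ are good.
Then $(X \setminus Z,R)$ is good if and only if $R\Gamma(\Spa(Z,R),\cC_i(n)) = 0$ for all~$n$.
\end{lemma}

\begin{proof}
Set $\cZ = \Spa(Z,R)$.
By the localization triangles, $(X \setminus Z,R)$ is good if and only if the composite
\[
 R\Gamma(Z_{\Nis},Ri^!\Lambda(n)) \longrightarrow R\Gamma(\cZ,\rho^*Ri^!\Lambda(n)) \overset{\gamma_i}{\longrightarrow} R\Gamma(\cZ,Ri^!\rho^*\Lambda(n))
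\]
is an isomorphism for all~$n$.
The first map is an isomorphism by (M2), because $(Z,R)$ is good.
\end{proof}

\begin{lemma} \label{descend}
Let $(A,A^+)$ be an admissible pair and $i : Z = \Spec \bar A \to \Spec A$ a nonempty admissible closed subscheme.
Let~$\bar A^+$ be the image of~$A^+$ in~$\bar A$.
Suppose that $(\bar A,\bar A^+)$ is pure and that all $\cC_i(n)$ vanish at those $p$-points of $\Spa(\bar A,\bar A^+)$ whose support is not the closed point.
Then $(A,A^+)$ is pure if and only if all $\cC_i(n)$ vanish at the closed point of $\Spa(\bar A,\bar A^+)$.
\end{lemma}

\begin{proof}
Let $a : z \to Z$ be the closed point.
All stalks in this proof are taken at the closed point of $\Spa(\bar A,\bar A^+)$.
By Proposition~\ref{cd}~(i), $\cC_i(n)$ has no cohomology on $\Spa(Z \setminus z,\bar A^+)$.
Hence $\cC_i(n)$ and $Ra^!\cC_i(n)$ have the same stalk.
By (M2), (\ref{criterion}) and the purity of $(\bar A,\bar A^+)$, the map $\gamma_a(Ri^!\Lambda(n))$ is an isomorphism on stalks.
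So~(\ref{transitive}) shows that the stalk of $Ra^!\cC_i(n)$ vanishes if and only if $\gamma_{ia}(\Lambda(n))$ is an isomorphism on stalks.
By~(\ref{criterion}) this holds for all~$n$ precisely when $(A,A^+)$ is pure.
\end{proof}

\begin{proposition} \label{pure}
Every admissible pair $(A,A^+)$ is pure.
\end{proposition}

\begin{proof}
We use induction on $e = \dim A$.
For $e = 0$ there is nothing to show.
For $e=1$ we argue as in \cite{HueCurves}, \S 3.
The ring~$A^+$ is a valuation ring of the fraction field~$L$ of~$A$.
So $(L,A^+)$ is strongly henselian, and Lemma~\ref{local-good} applies.
From now on let $e \ge 2$.

\emph{Step 1: We realize~$A$ on a projective line.}
The ring~$A$ is ind-\'etale over some affine space~$\A^r_B$.
Let $x \in \A^r_B$ and $b \in B$ be the images of its closed point.
As $e \ge 2$, the transcendence degree of $k(x)|k(b)$ is less than~$r$.
After permuting the coordinates, $k(x)$ is thus finite over~$k(x_0)$, where $x_0 \in \A^{r-1}_B$ is the projection of~$x$.

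Let~$K_0$ be the separable closure of~$k(x_0)$ in the residue field~$K$ of~$A$, and put $K_0^+ = K^+ \cap K_0$.
The extension $K|K_0$ is purely inseparable, so $(K_0,K_0^+)$ is $\tau$-henselian.
Let~$A_0$ be the henselian local ring that is ind-\'etale over~$\A^{r-1}_B$ with residue field~$K_0$, and let~$A_0^+$ be the preimage of~$K_0^+$.
Then $(A_0,A_0^+)$ is an admissible pair of dimension $e-1$.

The extension $K|K_0k(x)$ is separable and purely inseparable, hence trivial.
So~$K$ is the residue field of a closed point~$y$ of $\A^1_{K_0}$ lying over~$x$.
Both~$A$ and the henselization of $\P^1_{A_0}$ at~$y$ are henselian and ind-\'etale over~$\A^r_B$ with residue field~$K$.
Therefore they are isomorphic.

\emph{Step 2: Global and generic vanishing.}
Consider $i : \P^1_{K_0} \to \P^1_{A_0}$ over $S = \Spec A_0^+$, and the complex $\cC = \cC_i(n)$ on $\cP = \Spa(\P^1_{K_0},K_0^+)$.
Let~$U_0$ be the punctured spectrum of~$A_0$.
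By induction $(U_0,A_0^+)$ is good, and by Corollary~\ref{line-global} so is $(\P^1_{U_0},A_0^+)$.
The pairs $(\P^1_{A_0},A_0^+)$ and $(\P^1_{K_0},A_0^+)$ are good by Lemma~\ref{line-local}, applied to $(A_0,A_0^+)$ and to $(K_0,K_0^+)$.
Lemma~\ref{two-of-three} now gives
\begin{equation} \label{global}
 R\Gamma(\cP,\cC) = 0.
\end{equation}

Take a $p$-point of~$\cP$ whose support is the generic point of~$\P^1_{K_0}$.
Its localization in $\Spa(\P^1_{A_0},A_0^+)$ is given by an admissible pair of dimension $e-1$, in which $\P^1_{K_0}$ cuts out the closed point.
By induction and~(\ref{criterion}), the stalk of~$\cC$ vanishes at every such point.

\emph{Step 3: Vanishing at~$y$.}
Let $G = R\supp_*\cC$, a complex of Zariski sheaves on~$\P^1_{K_0}$.
By Step~2 and Proposition~\ref{cd}~(i) its generic stalk is zero.
Its cohomology sheaves are thus direct sums of skyscraper sheaves at closed points, and~(\ref{global}) forces $G = 0$.

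Let~$\cO_y$ be the local ring of~$\P^1_{K_0}$ at~$y$ and~$a$ the inclusion of its closed point.
On $\Spa(\cO_y,K_0^+)$ the map $\cC \to a_*a^*\cC$ is an isomorphism at all $p$-points by Step~2.
Using Proposition~\ref{cd}~(i) once more, we get
\[
 0 = G_y = R\Gamma(\Spa(\cO_y,K_0^+),\cC) = R\Gamma(\Spa(K,K_0^+),a^*\cC).
\]
As~$K^+$ is the integral closure of~$K_0^+$ in~$K$, we have $\Spa(K,K_0^+) = \Spa(K,K^+)$.
The pair $(K,K^+)$ is $\tau$-henselian, so the right hand side is the stalk of~$\cC$ at the point $(y,K^+)$.

By Step~1 the localization of $\Spa(\P^1_{A_0},A_0^+)$ at this point is $\Spa(A,A^+)$.
The quotient $\bar A = A \otimes_{A_0} K_0$ has dimension one, so $(\bar A,\bar A^+)$ is pure.
Lemma~\ref{descend} shows that $(A,A^+)$ is pure.
\end{proof}

\subsection{Proof of purity} \label{proof-purity}

\begin{proposition} \label{admissible-purity}
Let $i : Z \to X$ be a closed immersion of admissible $S$-schemes.
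Then $\gamma_i(\Lambda(n))$ is an isomorphism at every $p$-point of $\Spa(Z,S)$, for all~$n$.
\end{proposition}

\begin{proof}
We use induction on $\dim \cO_{Z,z}$, where~$z$ is the support of the point.
After localizing $\Spa(X,S)$ we are in the situation of Lemma~\ref{descend}.
Its hypothesis on the points with non-closed support holds by induction, and both pairs are pure by Proposition~\ref{pure}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-purity}]
We first recall purity for the Nisnevich topology.
On a regular $\F_p$-scheme the sheaf~$\mathcal K_n$ of Quillen $K$-groups has a Gersten resolution \cite{Pan}.
Its terms have no $p$-torsion, and $\mathcal K_n/p^m = \nu(n)$ (see \cite{GL} and \cite{Mor}, Theorem~5.1).
So $\nu(n)$ has a resolution whose term in degree~$q$ is the sum of the direct images of $\nu(n-q)$ from the points of codimension~$q$.
These terms are acyclic for~$i^!$ in the Nisnevich topology.
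By d\'evissage the part supported on~$Z$ is the corresponding resolution of $\nu(n-c)$ on~$Z$, shifted by~$c$.
Hence $Ri^!\nu(n) \cong \nu(n-c)[-c]$ on~$Z_{\Nis}$.

The morphism of the theorem is
\[
 \nu(n-c)[-c] \cong \rho^*Ri^!\nu(n) \overset{\gamma_i}{\longrightarrow} Ri^!\nu(n).
\]
Let $\Spa(A,A^+)$ be the localization of~$\cX$ at a geometric point of~$\cZ$.
The ring~$A$ is regular, and the ideal of~$Z$ is generated by a part $t_1,\ldots,t_c$ of a regular system of parameters.
Let $U \subseteq \Spec A$ be the complement of their zero locus.
By~(\ref{criterion}) we have to show that $\kappa_{U,A^+}$ is an isomorphism for~$\nu(n)$.

By Popescu's theorem (\cite{Stacks}, Tag~07GC), $A$ is a filtered colimit, along local homomorphisms, of local rings~$A_\lambda$ of smooth $\F_p$-schemes.
We may assume that the~$t_j$ come from compatible elements of the~$A_\lambda$.
These are linearly independent in the cotangent space of~$A_\lambda$ because their images in that of~$A$ are.
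So they define a regular subscheme.

Let~$K_\lambda$ be the separable closure of the residue field of~$A_\lambda$ in~$K$.
Replace~$A_\lambda$ by its henselian ind-\'etale extension with residue field~$K_\lambda$, and let~$A_\lambda^+$ be the preimage of~$A^+$.
This does not change the colimit.
Since~$K_\lambda$ is separably closed in~$K$, its valuation ring is strictly henselian and its absolute Galois group is a quotient of that of~$K$.
So $(A_\lambda,A_\lambda^+)$ is an admissible pair, and the zero locus of the~$t_j$ is admissible.
Let~$U_\lambda$ be its complement.

By Proposition~\ref{admissible-purity} and~(\ref{criterion}), each $\kappa_{U_\lambda,A_\lambda^+}$ is an isomorphism for~$\nu(n)$.
The functor $\nu(n)$ commutes with filtered colimits of rings, and both cohomology theories commute with limits.
Hence $\kappa_{U,A^+}$ is the colimit of these isomorphisms.
\end{proof}

We turn to mixed characteristic and take $\tau = t$.
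For an admissible $S$-scheme~$X$ let $u : \cX' = \Spa(X[1/p],S[1/p]) \to \cX$ be the open complement of the set of $p$-points.
The \emph{tame Tate twists} are
\[
 \T_m(n) = \begin{cases}
  \trunc_{\le n}R\sigma_*\Lambda(n)_{\et} & n \ge 0, \\
  u_!\sigma_*\mu_{p^m}^{\otimes n} & n < 0.
 \end{cases}
\]
For $n \ge 0$ this is the definition of \cite{Lue}, transferred to the adic site, and $\T_m(n) = \rho^*\Lambda(n)$ by~(\ref{truncation}).
The following result contains Theorem~\ref{intro-mixed}.

\begin{theorem} \label{mixed}
Let $i : Z \to X$ be a closed immersion of admissible $S$-schemes of pure codimension~$c$.
For all $n \in \Z$ there is a canonical isomorphism $\T_m(n-c)[-2c] \cong Ri^!\T_m(n)$ on $\Spa(Z,S)_t$.
\end{theorem}

\begin{proof}
Let $\Spa(A,A^+)$ be a tame localization of~$\cX'$.
The absolute Galois group of the residue field of~$A$ has order prime to~$p$.
So $H^q(A_{\et},-)$ vanishes on sheaves of $\Lambda$-modules for $q>0$.
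It follows that $\T_m(n) = R\sigma_*\mu_{p^m}^{\otimes n}$ on~$\cX'$ for all~$n$.
As $Ri^!$ commutes with $R\sigma_*$, Gabber's purity theorem $Ri^!\mu_{p^m}^{\otimes n} \cong \mu_{p^m}^{\otimes n-c}[-2c]$ (see \cite{Fuj}) gives the assertion over~$\cX'$.

Suppose that $n < c$.
Then $Ri^!\T_m(n)$ vanishes at all $p$-points.
For $n \ge 0$ this follows from Proposition~\ref{admissible-purity} and (M2).
For $n<0$ it follows from the localization triangle and Proposition~\ref{cd}~(i).
So $Ri^!\T_m(n)$ is the extension by zero of its restriction to~$\cX'$, as required.

Suppose that $n \ge c$.
By (M2) we may view $\gamma_i(\Lambda(n))$ as a morphism $\T_m(n-c)[-2c] \to Ri^!\T_m(n)$.
In view of Proposition~\ref{admissible-purity} it remains to see that it is an isomorphism over~$\cX'$.
After localizing, $Z$ is defined by regular parameters $t_1,\ldots,t_c$.
If the closed point lies over a point of codimension one of the base~$B$ of~$X$, we choose them so that the span of $t_1,\ldots,t_{c-1}$ in the cotangent space does not contain a uniformizer of~$B$.
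Then all the subschemes $V(t_1,\ldots,t_j)$ are admissible.
By~(\ref{transitive}) and (M2) we may therefore assume that $c = 1 \le n$.

In this case the map in~(\ref{criterion}) is
\[
 H^q(A[1/t_1]_{\Nis},\Lambda(n)) \longrightarrow H^q(A[1/t_1]_{\et},\mu_{p^m}^{\otimes n}).
\]
It is bijective for $q \le n$ by (M1).
For $q > n$ the source vanishes by (M1) and (M2).
The target lies between $H^q(A_{\et},\mu_{p^m}^{\otimes n})$ and $H^{q-1}((A/t_1)_{\et},\mu_{p^m}^{\otimes n-1})$, which vanish as $q \ge 2$.
\end{proof}

In characteristic~$p$, the next two corollaries are unconditional counterparts of results that Merici obtained from resolution of singularities (see \cite{Mer}).

\begin{corollary}
Let~$X$ be a regular noetherian $\F_p$-scheme over~$S$. Then
\[
 H^q(\Spa(X,S)_\tau,\nu(n)) \cong H^q(\Spa(\A^1_X,S)_\tau,\nu(n))
\]
for all~$q$ and all $n \ge 0$.
The same holds for the tame cohomology of $\T_m(n)$ if~$X$ is any admissible $S$-scheme.
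\end{corollary}

\begin{proof}
It suffices to treat the localizations $\Spa(A,A^+)$ of $\Spa(X,S)$.
Let $(A,A^+)$ be an admissible pair.
Apply Lemma~\ref{two-of-three} to the section at infinity of~$\P^1_A$, using Lemmas~\ref{local-good} and~\ref{line-local}.
By Propositions~\ref{admissible-purity} and~\ref{cd}~(i) we find that $(\A^1_A,A^+)$ is good, and the assertion follows from (M3).
For a regular $\F_p$-algebra~$A$ we pass to the limit as in the proof of Theorem~\ref{intro-purity}.
Away from the $p$-points, the assertion is homotopy invariance for the \'etale cohomology of $\mu_{p^m}^{\otimes n}$.
\end{proof}

\begin{corollary}
Let~$\bar X$ be a regular noetherian $\F_p$-scheme that is proper over~$S$, and let $j : X \to \bar X$ be the complement of a strict normal crossing divisor.
Then for all~$q$ and~$n$
\[
 H^q(\Spa(X,S)_\tau,\nu(n)) \cong H^q(\bar X_{\et},j_*\nu(n)).
\]
\end{corollary}

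\begin{proof}
Consider $c_{\bar X} : \Spa(X,S)_\tau = \Spa(X,\bar X)_\tau \to \bar X_{\et}$ as in Section~\ref{cohdim-sec}.
The direct image of $\nu(n)$ is $j_*\nu(n)$.
The stalks of the higher direct images are the groups $H^q(\Spa(A[1/t_1\cdots t_r],A),\nu(n))$, where~$A$ is regular and strictly henselian and the~$t_j$ are part of a regular system of parameters.
For $q>0$ and $r = 0$ they vanish.
By Theorem~\ref{intro-purity}, the group for~$r$ lies in an exact sequence between the corresponding groups for $(A,r-1,n)$ and $(A/t_r,r-1,n-1)$.
So it vanishes for $q>0$ by induction on~$r$.
\end{proof}

\begin{remark}
We do not prove purity for arbitrary regular schemes of mixed characteristic, nor for semistable ones.
Smoothness enters through (M1) and through Step~1 in the proof of Proposition~\ref{pure}.
\end{remark}

\section{Poincar\'e duality} \label{duality-sec}

\subsection{Construction of the pairing}

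Let~$k$ be a perfect field of characteristic~$p$ and $f : X \to \Spec k$ separated of finite type.
We write $\pi : \cX = \Spa(X,k) \to \Spa(k,k)$ and identify $\Spa(k,k)_\tau$ with the \'etale site of~$k$.
Choose a compactification $j : X \to \bar X$ with structure morphism~$\bar f$.
Let $\bar\pi$ be the structure morphism of $\bar\cX = \Spa(\bar X,k)$ and set $R\pi_! = R\bar\pi_*j_!$.

\begin{lemma} \label{support}
There is a natural isomorphism $R\pi_! \cong Rf_!\sigma^*$.
\end{lemma}

\begin{proof}
We have $\bar\cX = \Spa(\bar X,\bar X)$, and the morphism $c = c_{\bar X} : \bar\cX_\tau \to \bar X_{\et}$ satisfies $c\sigma = \mathrm{id}$ and $\bar f c = \bar\pi$.
For a sheaf~$\mathcal G$ on~$\bar\cX_\tau$ adjunction gives $Rc_*\mathcal G \to Rc_*R\sigma_*\sigma^*\mathcal G = \sigma^*\mathcal G$.
Let~$A$ be a strict henselization of~$\bar X$.
The corresponding stalk of $Rc_*\mathcal G$ is $R\Gamma(\Spa(A,A),\mathcal G)$.
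As $\Spa(A,A)$ is the localization of~$\bar\cX$ at the trivial valuation, this is the stalk of~$\sigma^*\mathcal G$.
Hence $Rc_* = \sigma^*$.
Finally $\sigma^*j_! = j_!\sigma^*$, as one sees on stalks.
\end{proof}

Let~$\cM_X$ be Moser's complex on~$X_{\et}$.
Its term in degree~$-r$ is $\bigoplus_x \iota_{x*}\nu(r)$, where $\iota_x : x \to X$ runs through the points whose closure has dimension~$r$.
If~$X$ is smooth of pure dimension~$d$, it is a resolution of $\nu(d)[d]$.
The \'etale duality theorem provides a trace map $Rf_!\cM_X \to \Lambda$ such that
\begin{equation} \label{etale-duality}
 R\Hom_X(G,\cM_X) \longrightarrow R\Hom_k(Rf_!G,\Lambda)
\end{equation}
is a quasi-isomorphism for every \'etale sheaf~$G$ of $\Lambda$-modules.
It is due to Moser for finite~$k$ (\cite{Mos}, Theorem~5.6).
For perfect~$k$ see \cite{Gei10}, \S 4, where it is stated for all torsion sheaves in terms of Bloch's complex of zero cycles, whose reduction modulo~$p^m$ is quasi-isomorphic to~$\cM_X$; see also \cite{JSS}.

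Let~$\cD_X$ be the complex on~$\cX_\tau$ obtained by applying~$\sigma_*$ to each term of~$\cM_X$.
By Lemma~\ref{support} we have a trace map
\[
 R\pi_!\cD_X = Rf_!\sigma^*\sigma_*\cM_X \longrightarrow Rf_!\cM_X \longrightarrow \Lambda.
\]
Applying $R\pi_!$ and composing with the trace gives, for every sheaf~$\cF$ on~$\cX_\tau$, a map
\[
 \alpha_X(\cF) : R\Hom_{\cX}(\cF,\cD_X) \longrightarrow R\Hom_k(R\pi_!\cF,\Lambda).
\]

\subsection{Comparison with the \'etale dualizing complex}

The following vanishing is well known.
We recall the proof, which is the standard contraction argument for the Cartier operator.

\begin{lemma} \label{affine}
Let~$U$ be smooth and affine of pure dimension~$r$ over an algebraic closure~$\bar k$ of~$k$.
Then $H^q(U_{\et},\nu(r)) = 0$ for $q>0$.
\end{lemma}

\begin{proof}
The sheaf $\nu_m(r)$ is an iterated extension of copies of $\nu_1(r)$ (\cite{CTSS}, \S 1.4), so we may assume $m=1$.
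Then $\nu(r)$ is the kernel of the surjection $1-C : \Omega^r_U \to \Omega^r_U$, where~$C$ is the Cartier operator.
We have to show that $1-C$ is surjective on $M = \Omega^r(U)$.

Choose generators $x_1,\ldots,x_N$ of the $\bar k$-algebra $\cO(U)$ and finitely many generators~$\omega_i$ of the module~$M$.
Let~$M_l$ be the $\bar k$-span of the $x^a\omega_i$ with $|a| \le l$.
The finitely many forms $C(x^a\omega_i)$ with all $a_j < p$ lie in some~$M_h$.
The rule $C(g^p\omega) = gC(\omega)$ gives $C(M_l) \subseteq M_{\lfloor l/p \rfloor + h}$.
So~$M_l$ is stable under~$C$ for $l \ge 2h$.

Such an~$M_l$ is the direct sum of a subspace on which~$C$ is nilpotent and one on which it is bijective.
On the first, $1-C$ is bijective.
On the second, $1-C = C(C^{-1}-1)$ is surjective by Lang's theorem, as $C^{-1}$ is $p$-linear.
\end{proof}

\begin{proposition} \label{dualizing}
The natural map $\cD_X \to R\sigma_*\cM_X$ is a quasi-isomorphism.
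If~$X$ is smooth of pure dimension~$d$, then $\cD_X \cong \nu(d)[d]$.
\end{proposition}

\begin{proof}
Let $\Spa(A,A^+)$ be a localization of~$\cX$.
The strictly henselian $k$-algebra~$A^+$ contains~$\bar k$, so~$A$ is ind-\'etale over~$X_{\bar k}$.
If the closure of $x \in X$ has dimension~$r$, then $\Spec A \times_X x$ is a limit of smooth affine $\bar k$-schemes of pure dimension~$r$ along \'etale maps.
By Lemma~\ref{affine} it has no higher cohomology with coefficients in~$\nu(r)$.
Thus $R(\sigma\iota_x)_*\nu(r)$ is concentrated in degree zero.
Taking for~$A$ the strict henselizations of~$X$, we see that the same is true for $R\iota_{x*}\nu(r)$.
Hence the terms of~$\cM_X$ are $\sigma_*$-acyclic, which proves the first assertion.

If~$X$ is smooth of pure dimension~$d$, Lemma~\ref{affine} also gives $H^q(A_{\et},\nu(d)) = 0$ for $q>0$.
So $R\sigma_*\cM_X = R\sigma_*\nu(d)[d] = \nu(d)[d]$.
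\end{proof}

\subsection{Proof of Poincar\'e duality}

By Proposition~\ref{dualizing}, the next theorem contains Theorem~\ref{intro-duality}.

\begin{theorem}
Let~$X$ be separated of finite type over a perfect field~$k$ of characteristic~$p$.
Then $\alpha_X(\cF)$ is a quasi-isomorphism for every sheaf~$\cF$ of $\Lambda$-modules on $\Spa(X,k)_\tau$.
\end{theorem}

\begin{proof}
By Proposition~\ref{dualizing} and adjunction,
\[
 R\Hom_{\cX}(\cF,\cD_X) = R\Hom_{\cX}(\cF,R\sigma_*\cM_X) = R\Hom_X(\sigma^*\cF,\cM_X).
\]
This identification applies~$\sigma^*$ and composes with $\sigma^*\sigma_*\cM_X \to \cM_X$.
By Lemma~\ref{support} and the definition of the trace, it carries $\alpha_X(\cF)$ to the map~(\ref{etale-duality}) for $G = \sigma^*\cF$.
\end{proof}

\begin{corollary}
Let~$k$ be algebraically closed and~$X$ smooth of pure dimension~$d$.
Then for all sheaves~$\cF$ on~$\cX_\tau$ and all~$q$ the Yoneda pairing induces an isomorphism
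\[
 \Ext^{d-q}_\Lambda(\cF,\nu(d)) \overset{\sim}{\longrightarrow} \Hom(H^q_c(\cX_\tau,\cF),\Lambda).
\]
\end{corollary}

\begin{proof}
The ring~$\Lambda$ is injective as a module over itself.
\end{proof}

\begin{remark}
The proof explains why horizontal constructibility is not needed.
Both sides of the duality depend only on~$\sigma^*\cF$, the restriction of~$\cF$ to the trivial valuations.
For example, both vanish for a sheaf on a curve that is supported at a nontrivial valuation.
\end{remark}

\end{document}
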